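\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\frakX}{\mathfrak{X}}

\title[Growth of the number of rational curves]
{Toric degenerations and the growth of the number of rational curves
on projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the growth of the number of rational curves through general
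points and subvarieties of a projective manifold of any dimension. After
division by factorials, this number has an exponential growth rate, which
is a concave function on the interior of the cone of problems that have
solutions. If the problem has a regular real solution through two point
conditions, the maximal number of real solutions of its multiples is
logarithmically equivalent to the number of complex ones. The results apply
to all rationally connected manifolds, and to the Gromov--Witten invariants
of rational homogeneous spaces.
\end{abstract}

\maketitle

\section{Introduction}
Let $N_d$ be the number of rational plane curves of degree $d$ through
$3d-1$ general points. Di Francesco and Itzykson \cite{DI} found that
$N_d/(3d-1)!$ has an exponential growth rate, which they compared to an
entropy; see \cite{TW} for finer asymptotics. Itenberg, Kharlamov and
Shustin determined the leading term of the logarithm of such numbers for
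blow-ups of the plane \cite{IKS2}, and for real curves on toric del Pezzo
surfaces \cite{IKS1}. For $\bP^3$, see \cite{BM}. Zinger \cite{Z}
conjectured the existence of growth rates for $\bP^3$ with mixed incidence
conditions, and raised the question for other manifolds. To our knowledge,
no general answer is known in dimension three or more, even for the leading
term.

We solve this problem for the number of rational curves on an arbitrary
projective manifold $X$, when a positive proportion of the conditions are
points. The simplest case reads as follows. Let $n=\dim X$, put
$m(\beta)=(-K_X\cdot\beta+n-3)/(n-1)$, and let $N(\beta)$ be the number of
rational curves of class $\beta$ through $m(\beta)$ general points. If
$m(\beta)\ge2$ and $N(\beta)\neq0$, then
\[
\lim_{k\to\infty}\left(\frac{N(k\beta)}{m(k\beta)!}\right)^{1/k}
\]
exists and is finite and positive. Here $k$ runs through all integers for
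which $m(k\beta)$ is an integer.

The proof uses no recursion formula. We degenerate a neighbourhood of one
rational curve to its normal bundle, which is a toric variety, and lift
curves from there. For surfaces, the use of the normal bundle is due to
\cite{IKS2}. In higher dimensions there is a further difficulty: two
solutions are usually disjoint, so they cannot be glued. We construct in
the toric variety an obstructed curve which forces \emph{every} pair of
solutions to attach to it at two prescribed points. This makes the counts
almost supermultiplicative.

Section 2 describes the degeneration. In Section 3 we prove two theorems.
The first (Theorem \ref{main} and Corollary \ref{ray}) gives the growth
rate and its concavity. The second (Theorem \ref{real}) concerns real
curves. Section 4 applies them to rationally connected manifolds and to
homogeneous spaces. The limits of the results are stated in
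Remark \ref{limits}.

\section{Toric degeneration along a rational curve}
Throughout, $X$ is a complex projective manifold of dimension $n\ge2$. By
\emph{the real case} we mean that $X$ and all the given data are defined
over $\bR$, with $\bP^1$ carrying its standard real structure. The normal
bundle of an immersion $f$ is written $\cN_f$.

Let $g:\bP^1\to X$ be an immersion. Pulling back the complex structure by a
tubular map, we obtain a complex manifold $Y\supset\bP^1$ and a local
biholomorphism $Y\to X$ extending $g$. In the real case we choose the
tubular map equivariantly.

\begin{df}
The \emph{toric degeneration along $g$} is the deformation to the normal
cone $\varepsilon:\frakX\to\bC$ of $\bP^1\subset Y$. Its fibre over
$\varepsilon\ne0$ is $Y$. Its central fibre $X_0$ is the total space of
$\cN_g$, which is toric since $\cN_g$ splits.
\end{df}

If $(x,y)$ are coordinates on $Y$ with $\bP^1=\{y=0\}$, then $\frakX$ has
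coordinates $(x,y,\varepsilon)$, and it maps to $Y$ by
$(x,y,\varepsilon)\mapsto(x,\varepsilon y)$.

A map $f_0:\bP^1\to X_0$ is a pair $(\phi,y)$ with $\phi:\bP^1\to\bP^1$ and
$y\in H^0(\phi^*\cN_g)$. We always take $\phi$ simply ramified, of degree
$k\ge2$. Its ramification set $R$ has $2k-2$ points. For $\rho\in R$ the
derivative $y'(\rho)$ is a well-defined element of the fibre of $\cN_g$, up
to a scalar, because $d\phi(\rho)=0$.

\begin{lem}\label{normal}
If $y'(\rho)\neq0$ for all $\rho\in R$, then $f_0$ is an immersion. The
bundle $\cN_{f_0}$ is the sheaf of sections of $\phi^*\cN_g$ which are
allowed a simple pole in the direction $y'(\rho)$ at each $\rho\in R$.
\end{lem}
\proof
The vertical vectors give a map $\phi^*\cN_g\to\cN_{f_0}$, which is an
isomorphism off $R$. Near $\rho$ write $f_0=(z^2,y(z))$. Then $\cN_{f_0}$
is generated by the vertical vectors and $\partial_x$, with the relation
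$2z\,\partial_x=-y'(z)$.\qed

\begin{lem}\label{lift}
If $\cN_g$ is ample, the maps $f:\bP^1\to\frakX$ near $f_0$ form a manifold
$\cH$. For $w_1\ne w_2$, the evaluation
\[
\cH\to\frakX\times_\bC\frakX,\qquad f\mapsto(f(w_1),f(w_2))
\]
is a submersion at $f_0$.
\end{lem}
\proof
The bundle $f_0^*T_{X_0}$ is an extension of ample bundles. So $H^1$
vanishes for it and for its twist by $-w_1-w_2$. The bundle $f_0^*T_\frakX$
is an extension of $\cO$ by $f_0^*T_{X_0}$. Hence the deformations of $f_0$
are unobstructed, and the differential of the evaluation is onto.\qed

\begin{lem}\label{cover}
Let $P\subset\bP^1(\bR)$ be finite. For each $k\geq 2$ there is a nonempty
open set of real maps $\phi$ of degree $k$ with $2k-2$ distinct real
ramification points and $k$ distinct real points over each point of $P$.
\end{lem}
\proof
For small real $c\neq0$, the function $z+\sum_{a=1}^{k-1}c^2/(z-a)$ has two
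real critical points near each $a$. It has $k$ distinct real points over
every point of an interval around $\infty$. Compose it with a real M\"obius
transformation taking this interval to one containing $P$. The conditions
are open.\qed

\section{Counting rational curves via toric degeneration}
In this section we lift two kinds of curves from $X_0$ to $X$. Those of the
first kind solve our enumerative problems. Those of the second kind are
used to glue solutions together.

\subsection{Incidence conditions}
Fix irreducible closed subvarieties $\cZ_i\subset T_i\times X$ of
codimension $c_i\ge2$, for $0\le i\le r$. We assume that $T_i$ is a smooth
irreducible variety, and that $\cZ_i$ dominates both $T_i$ and $X$. Let
$\cZ_i^\circ$ be the dense open subset on which both projections are
smooth. We write $Z_t^\circ\subset Z_t\subset X$ for the fibres over
$t\in T_i$. \emph{We always take $T_0=X$ and let $\cZ_0$ be the diagonal},
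so the conditions with $i=0$ are points.

Put $\Lambda=H_2(X,\bZ)\times\bZ^{r+1}$ and $e=(0;1,0,\dots,0)$. An element
$v=(\beta;m_0,\dots,m_r)$ of $\Lambda$ is called a \emph{type}. We set
\[
\delta(v)=-K_X\cdot\beta-\sum m_i(c_i-1),\qquad M(v)=\sum m_i,
\]
and, if all $m_i\ge0$,
\[
v!=\prod m_i!,\qquad T^v=\prod T_i^{m_i}.
\]
We regard $t\in T^v$ as a labelled list $(t_j)$ of $M(v)$ conditions.

\begin{df}
A \emph{solution} for $t\in T^v$ is a map $f:\bP^1\to X$ of class $\beta$
with distinct marked points $z_j$ such that $f(z_j)\in Z^\circ_{t_j}$, up
to reparametrization. It is \emph{transverse} if $f$ is an immersion and is
not tangent to $Z_{t_j}$ at $z_j$. In this case we put
\[
Q_j=T_{f(z_j)}X/(TZ_{t_j}+\operatorname{im}df),\qquad
\cN'_f=\ker\Bigl(\cN_f\to\bigoplus Q_j\Bigr),
\]
where $Q_j$ is placed at $z_j$. A transverse solution is \emph{regular} if
$\cN'_f\cong\cO(-1)^{n-1}$. A solution is \emph{real} if $f$ and all the
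$z_j$ are real.
\end{df}

We have $\chi(\cN_f')=\delta(v)+n-3$. Adding a point condition at an
unmarked point of the curve twists $\cN'_f$ by $\cO(-1)$. In particular,
point conditions can be moved along the curve without changing the
isomorphism class of $\cN'_f$.

Let $\cM(v)$ be the stack of triples $(f,(z_j),t)$, where $(f,(z_j))$ is a
genus zero stable map of class $\beta$ with $H^1(f^*T_X)=0$, and
$f(z_j)\in Z_{t_j}^\circ$. Since $\cZ_i^\circ\to X$ is smooth, $\cM(v)$ is
smooth of dimension $\dim T^v+\delta(v)+n-3$, and the smoothing parameters
of the nodes are part of a system of local coordinates. Let
$\pi:\cM(v)\to T^v$ be the projection.

\begin{lem}\label{etale}
At a transverse solution in $\cM(v)$, the kernel of $d\pi$ is
$H^0(\cN_f')$, and the cokernel is
$H^1(\cN'_f)=\operatorname{coker}(H^0(\cN_f)\to\bigoplus Q_j)$. A solution
is regular if and only if it lies in $\cM(v)$ and $\pi$ is \'etale there.
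\end{lem}
\proof
A variation of $t_j$ displaces $Z_{t_j}$. This gives a map from the tangent
space of $T^v$ to $\bigoplus Q_j$, which is onto by the smoothness of
$\cZ_i^\circ\to X$. At a transverse solution, a tangent vector to $\cM(v)$
is a variation of $t$ together with a section of $\cN_f$ having the same
image in $\bigoplus Q_j$. This proves the first claim.

It remains to see that $d\pi$ has a kernel at a solution which is not
transverse. If the image of $df(z_j)$ lies in $TZ_{t_j}$, move $z_j$.
Otherwise $df$ vanishes at an unmarked point. Take a vector field $\theta$
with a simple pole there, vary $f$ by $df(\theta)$, and vary each $z_j$ by
$-\theta(z_j)$.\qed

\begin{df}
We write $N(v)$ for the number of regular solutions for general $t\in T^v$.
In the real case, $N_\bR(v)$ is the maximum over $t\in T^v(\bR)$ of the
number of real regular solutions.
\end{df}

Regular solutions persist under small changes of $t$. So no $t$ has more
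than $N(v)$ of them, and $N_\bR(v)$ is attained on an open set. Suppose
$\delta(v)=3-n$ and $m_0\ge1$. Rational curves of class $\beta$ through a
general point are free \cite[II.3]{K}. By generic smoothness, \emph{all}
solutions for general $t$ are then regular. Thus $N(v)$ is the usual
enumerative number.

\begin{lem}\label{direction}
Let $f$ be a regular solution with point conditions $p=f(z_1)$ and
$p'=f(z_2)$. Vary $p'$ and fix the other conditions. Then the tangent
direction of the solution at $z_1$ is a submersive function of $p'$.
\end{lem}
\proof
The first order variations are the sections of
$\cN'_f(z_2)\cong\cO^{n-1}$. The variation of the direction is their value
in the fibre of this bundle at $z_1$.\qed

\subsection{Preliminary estimates}
Fix an embedding $X\subset\bP^\ell$, and put $|v|=\deg\beta+M(v)$. The
letter $C$ denotes various constants independent of $v$.

\begin{lem}\label{upper}
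$N(v)\le C^{|v|}\,v!$.
\end{lem}
\proof
Let $d=\deg\beta$ and $M=M(v)$. Choose $a$ such that $X$ and all the $Z_t$
are cut out by forms of degree $a$. Regard $f$ as a point of $\bP^D$, where
$D=(\ell+1)(d+1)-1$, and $(z_j)$ as a point of $\bC^M\subset\bP^M$. Each
equation expressing $f(\bP^1)\subset X$ or $f(z_j)\in Z_{t_j}$ has degree
$a$ in $f$ and total degree at most $ad$ in $(z_j)$. So it is a section of
$\cO(a,ad)$.

The parametrizations of a regular solution form an irreducible open subset
of the common zero set. Hence distinct regular solutions give distinct
irreducible components. The refined B\'ezout theorem \cite[\S12.3]{F} gives
\[
N(v)\le\binom{D+M}{M}a^D(ad)^M\le(2a)^{D+M}d^M .
\]
Finally $d^M\le M!\exp(d)$ and $M!\le(r+1)^Mv!$.\qed

\medskip
The next lemma is a variant of standard results on almost superadditive
sequences \cite{BE} and on semigroups \cite{KK}.

\begin{lem}\label{fekete}
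Let $\Sigma\subset\Lambda$ be a nonempty semigroup on which $|\cdot|\ge2$.
Let $G$ be the group it generates, and $\cC^\circ$ the relative interior of
the convex cone it spans. Suppose $b:\Sigma\to\bR$ satisfies
\[
b(\sigma)\le C|\sigma|,\qquad
b(\sigma+\sigma')\ge b(\sigma)+b(\sigma')-C\log|\sigma+\sigma'|.
\]
Then there is a concave, positively homogeneous function
$s:\cC^\circ\to\bR$ with the following property. If $\sigma_j\in G$,
$\tau_j\to\infty$ and $\sigma_j/\tau_j\to u\in\cC^\circ$, then
$\sigma_j\in\Sigma$ for large $j$, and $b(\sigma_j)/\tau_j\to s(u)$.
\end{lem}
\proof
Splitting $k$ as $\lfloor k/2\rfloor+\lceil k/2\rceil$, we get by induction
\[
b(k\sigma)\ge kb(\sigma)-C(k-1)\log|\sigma|-3C(k-\sqrt k).
\]
So, for some constant $C_1$,
\begin{equation}\label{mult}
b(k\sigma)\ge k\bigl(b(\sigma)-C_1\log|\sigma|\bigr).
\end{equation}

Fix $u\in\cC^\circ$. Choose finitely many $\gamma_i\in\Sigma$ which
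generate $G$, and whose cone contains $u$ in its relative interior. There
is a neighbourhood $W$ of $u$ in $G\otimes\bR$ whose elements are
combinations of the $\gamma_i$ with coefficients between two positive
constants. Let $\sigma\in G$ with $\sigma/\tau\in W$. Round the
coefficients of $\sigma$ down. The remainder lies in a fixed finite subset
of $G$, so it is a bounded integral combination of the $\gamma_i$. Hence,
for large $\tau$, $\sigma$ is a combination of the $\gamma_i$ with positive
integer coefficients of size $O(\tau)$. By \eqref{mult},
\begin{equation}\label{deep}
\sigma\in\Sigma,\qquad b(\sigma)\ge-C_u\tau .
\end{equation}

Let $s(u)$ be the supremum of $\limsup b(\sigma_j)/\tau_j$ over all
sequences as in the statement. It is finite. Given $0<\eta<1$, choose
$\sigma\in\Sigma$ and $\tau$ such that
\[
b(\sigma)-C_1\log|\sigma|\ge(s(u)-\eta)\tau,\qquad
u':=\eta^{-1}\bigl(u-(1-\eta)\sigma/\tau\bigr)\in W .
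\]
For an arbitrary sequence as in the statement, write
$\sigma_j=k_j\sigma+\sigma_j'$ with
$k_j=\lfloor(1-\eta)\tau_j/\tau\rfloor$. Then
$\sigma_j'/(\eta\tau_j)\to u'$. By \eqref{mult} and \eqref{deep},
\[
\liminf b(\sigma_j)/\tau_j\ge(1-\eta)(s(u)-\eta)-C_u\eta .
\]
Letting $\eta\to0$ proves convergence. Homogeneity is clear, and the
assumption on $b$ gives $s(u_1+u_2)\ge s(u_1)+s(u_2)$.\qed

\subsection{Curves in $X_0$ and their lifts to $X$}
Let $(g,(z_j))$ be a regular solution of type $v$ with $m_0\ge2$. Write
$\cN'_g=\cO(-1)\otimes V$, where $\dim V=n-1$. Dropping the point
conditions gives a subsheaf $\cO(m_0-1)\otimes V$ of $\cN_g$ of full rank.
So all summands of $\cN_g$ have degree at least $m_0-1$. Fix an unmarked
point $x_0\in\bP^1$, and put $x=g(x_0)$.

Take $f_0=(\phi,y)$ as in Lemma \ref{normal}, with $\phi$ unramified over
$x_0$ and over the $z_j$. Mark all points of the fibres $\phi^{-1}(z_j)$.
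We attach incidence conditions to every $f\in\cH$ as follows. Near
$g(z_j)$, choose a local section $p\mapsto(t_j(p),p)$ of
$\cZ_i^\circ\to X$ through the given condition. For $\varepsilon\ne0$, we
impose the condition $t_j(f(z))$ at $z\in\phi^{-1}(z_j)$.

The distribution $p\mapsto T_pZ_{t_j(p)}$ is spanned, in the coordinates of
$Y$, by vectors $(a,b)$ whose $y$-components $b$ are independent. In the
coordinates of $\frakX$ it is spanned by the vectors $(\varepsilon a,b)$.
So it extends over $X_0$, where it becomes the vertical subspace given by
its image in $\cN_g$. Since $f_0$ is not vertical at the marked points, we
obtain two conclusions.
\begin{itemize}
\item Each $f\in\cH$ near $f_0$ with $\varepsilon\ne0$ gives a transverse
solution of type $kv$ in $X$, with ample normal bundle.
\item The bundles $\cN'_f$ extend to a holomorphic family over $\cH$. By
Lemma \ref{normal}, $\cN'_{f_0}$ is obtained from
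$\phi^*\cN_g'=\cO(-k)\otimes V$ by allowing simple poles along the lines
$\bC y'(\rho)\subset V$, for $\rho\in R$.
\end{itemize}

\begin{df}
An integer $k\geq 1$ is \emph{admissible} if $n-1$ divides $2(k-1)$. For
such $k$ we put
\[
v_k=kv-\frac{(k-1)(n-3)}{n-1}\,e .
\]
\end{df}

The $v_k$ are exactly the types $kv+je$ with $k\ge1$ and $\delta=3-n$. The
type $v_k$ has at least $k+1$ point conditions.

\begin{prop}\label{multiple}
For every admissible $k\ge n$, there is a regular solution of type $v_k$
passing through $x$ at an unmarked point. In the real case it can be taken
real.
\end{prop}
\proof
Let $z_1,z_2$ carry point conditions. Take $y$ to be a section of the
pull-back of $\cN_g'(z_1+z_2)=\cO(1)\otimes V$. The total space of
$\cO(1)\otimes V$ is $\bP^n\setminus\bP^{n-2}$. So a general pair
$(\phi,y)$ is also a general rational curve of degree $k$ in $\bP^n$.

For $k\ge n$ such a curve is immersed, and the degrees of the summands of
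its normal bundle differ by at most one \cite{S,R}. This bundle is
therefore $\cO(k+l)^{n-1}$, where $l=2(k-1)/(n-1)$. By Lemma \ref{normal},
it is the modification of $\cO(k)\otimes V$ along the lines
$\bC y'(\rho)$. Hence $\cN'_{f_0}\cong\cO(l-k)^{n-1}$. This bundle is
rigid, so all nearby $\cN'_f$ have the same splitting.

Fix $w\in\phi^{-1}(x_0)$. Subtracting from $y$ a pulled back section does
not change the $y'(\rho)$, so we may assume $y(w)=0$. By Lemma \ref{lift}
there is a nearby $f$ with $\varepsilon\neq0$ and $f(w)=x$. Remove $k-1-l$
point conditions, or add $l+1-k$ of them if $k-1-l$ is negative. The result
is regular of type $v_k$.

In the real case, take $\phi$ in the open set of Lemma \ref{cover}, which
is Zariski dense, and make all other choices real.\qed

\begin{df}
A \emph{connector} is a transverse solution $a$ with at least three point
conditions, such that $\cN_a$ is ample and
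\[
\cN_a'\cong\cO(-5)\oplus\cO(-1)^{n-2},
\]
together with two distinct unmarked points $w_1,w_2$. We call
$p_i=a(w_i)$ its \emph{ends}. We write $H_i\subset T_{p_i}X$ for the
hyperplane which is the preimage of the fibre of $\cO(-1)^{n-2}$ at $w_i$.
\end{df}

\begin{prop}\label{connector}
There are a type $\alpha\in\bZ v+\bZ e$ and a neighbourhood $U$ of $x$, in
the classical topology, such that any $p_1,p_2\in U$ are the ends of a
connector of type $\alpha$. In the real case, real points are the ends of a
real connector.
\end{prop}
\proof
By Proposition \ref{multiple} we may replace $g$ by a solution through $x$
with $m_0\ge5$. Then the summands of $\cN_g$ have degree at least $4$. Take
$k=3n-4$, and take distinct points $w_1,w_2\in\phi^{-1}(x_0)$. The divisor
$2R+w_1+w_2$ has degree $4k-2$, while the summands of $\phi^*\cN_g$ have
degree at least $4k$. So the values $y(w_1),y(w_2)$ and all the derivatives
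$y'(\rho)$ can be prescribed arbitrarily.

Divide the $6n-10$ points of $R$ into sets $R_1,\dots,R_{n-1}$ of sizes
$2,6,\dots,6$. Choose a basis of $V$. Let $y(w_1)=y(w_2)=0$, and let
$y'(\rho)$ be the $i$-th basis vector for $\rho\in R_i$. Then
\[
\cN'_{f_0}=\bigoplus_i\cO(-k)(R_i)\cong\cO(2-k)\oplus\cO(6-k)^{n-2}.
\]
This bundle is not rigid when $n\geq 3$, so we have to show that its
splitting can be preserved in the lift.

Move $y'(\rho)$, for $\rho\in R_i$, towards the $j$-th basis vector, where
$j\ne i$. The Kodaira--Spencer class lies in the summand
$H^1(\cO(R_j-R_i))$ of $H^1(\operatorname{End}\cN_{f_0}')$. It is the image
of a generator at $\rho$ under the connecting map of
\[
0\to\cO(R_j-R_i)\to\cO(R_j)\to\cO_{R_i}\to0 .
\]
These classes span the summand, since $H^1(\cO(R_j))=0$. So the variations
of $y$ vanishing at $w_1,w_2$ surject onto
$H^1(\operatorname{End}\cN_{f_0}')$.

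Let $B$ be the base of the versal deformation of $\cN_{f_0}'$. Together
with Lemma \ref{lift}, this shows that the classifying map and the
evaluation define a submersion
\[
\cH\to B\times(\frakX\times_\bC\frakX)
\]
at $f_0$. Fix a small $\varepsilon\ne0$. Every pair of points near $(x,x)$
is then $(f(w_1),f(w_2))$ for some $f$ with $\cN'_f\cong\cN_{f_0}'$.
Removing $k-7$ point conditions, or adding $7-k$, gives a connector.

In the real case take $\phi$ from Lemma \ref{cover} and take $y$ real. The
submanifold of $\cH$ on which the splitting is unchanged is invariant under
conjugation, and we use its real points.\qed

\subsection{Gluing solutions along a connector}
Put $\kappa=\alpha-2e$. Let $v',v''$ be types with $\delta=3-n$ and
$m_0\ge2$. Fix a connector $a$ of type $\alpha$, with conditions
$t_a\in T^\alpha$ and ends $p_1,p_2$. Fix also $t\in T^{v'+v''-2e}$.

A \emph{gluing datum} consists of a division of the labelled list $t$ into
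lists $t'\in T^{v'-e}$ and $t''\in T^{v''-e}$, together with regular
solutions $f_1$ for $(p_1,t')$ and $f_2$ for $(p_2,t'')$. We require that
the tangent line of $f_i$ at $p_i$ is not contained in $H_i$.

\begin{prop}\label{glue}
There is $\tilde t_a$ arbitrarily near $t_a$ such that the gluing data give
pairwise distinct regular solutions of type $v'+v''+\kappa$ for
$(\tilde t_a,t)$. In the real case $\tilde t_a$ is real, and real data give
real solutions.
\end{prop}
\proof
By Lemma \ref{etale}, $\cM(\alpha)\to T^\alpha$ is an immersion at $a$,
with normal space $H^1(\cN_a')$. This space is dual to
\[
H^0\bigl((\cN_a')^\vee\otimes\omega_{\bP^1}\bigr)=H^0(\cO(3)).
\]
Choose an affine coordinate on $\bP^1$ which is finite at $w_1,w_2$. The
monomial basis identifies $H^1(\cN_a')$ with $\bC^4$, and evaluation of
cubics at $w$ becomes
\[
\nu(w)=(1,w,w^2,w^3).
\]
Choose coordinates $(\xi,\eta)$ on $T^\alpha$, centred at $t_a$, in which
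the local image of $\cM(\alpha)$ is $\{\eta=0\}$ and $d\eta$ induces this
identification at $t_a$. For small $\zeta\ne0$ put
\begin{equation}\label{target}
\tilde t_a=\bigl(0,\ \zeta(\nu(w_1)+\nu(w_2))\bigr).
\end{equation}
This point does not depend on the gluing datum.

Now fix a datum, and attach $f_i$ to $a$ at $w_i$. All three components are
free and birational onto their images. So we get a point of
$\cM=\cM(v'+v''+\kappa)$ without automorphisms. Let $s_1,s_2$ be the
smoothing parameters of the nodes. Since the $f_i$ are regular, a nearby
point of $\{s_1=s_2=0\}$ is determined by a point of $\cM(\alpha)$, the
positions $u_1,u_2$ of the nodes on the middle component, and $t$. Extend
$u_1,u_2$ to functions on $\cM$. Then
\[
(\xi,t,u_1,u_2,s_1,s_2)
\]
are local coordinates on $\cM$. In them $\pi=(\xi,t,\eta)$, and $\eta=0$
when $s_1=s_2=0$. From now on we put $\xi=0$ and keep $t$ fixed.

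We compute $\partial\eta/\partial s_i$ at $s=0$. First order deformations
of the nodal curve are sections of its normal bundle. By
\cite[Lemma 2.6]{GHS}, such a section restricts on the middle component to
a meromorphic section $\sigma$ of $\cN_a$. It has at most a simple pole at
each node, in the direction of the other branch, and the pole is present
exactly when the node is smoothed to first order. For
$\partial/\partial s_i$ there is thus exactly one pole, at $u_i$.

As in Lemma \ref{etale}, $\partial\eta/\partial s_i$ is the class of the
values of $\sigma$ in $\bigoplus Q_j$. Its pairing with
$\psi\in H^0((\cN_a')^\vee\otimes\omega_{\bP^1})$ is
\[
\sum_j\operatorname{Res}_{z_j}\langle\psi,\sigma\rangle
=-\operatorname{Res}_{u_i}\langle\psi,\sigma\rangle .
\]
All $\psi$ annihilate the summand $\cO(-1)^{n-2}$. For $u$ near $w$, the
residue of $\sigma$ does not lie in this summand, by the condition on
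$H_i$. It follows that
\[
\eta=s_1\lambda_1(u)\,\nu(u_1)+s_2\lambda_2(u)\,\nu(u_2)+O(|s|^2),
\]
with holomorphic functions $\lambda_i$ which do not vanish at
$w=(w_1,w_2)$.

Put $s_i=\zeta q_i$. After division by $\zeta$, the condition imposed by
\eqref{target} is the holomorphic equation
\[
q_1\lambda_1(u)\nu(u_1)+q_2\lambda_2(u)\nu(u_2)+O(\zeta)=\nu(w_1)+\nu(w_2).
\]
For $\zeta=0$ it has the solution $u=w$, $q_i=1/\lambda_i(w)$. The Jacobian
with respect to $(q,u)$ is invertible there, because
$\nu(w_1),\nu'(w_1),\nu(w_2),\nu'(w_2)$ are linearly independent. By the
implicit function theorem, for small $\zeta\ne0$ there is a solution with
$s_1s_2\ne0$, at which $\pi$ is \'etale. It is regular by
Lemma \ref{etale}.

There are finitely many data, so one $\zeta$ serves for all of them. The
solutions are distinct, since they tend to distinct marked stable maps as
$\zeta\to0$. In the real case, $\zeta$ and all the coordinates can be taken
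real.\qed

\begin{cor}\label{super}
If $N(v')>0$ and $N(v'')>0$, then $\tilde v=v'+v''+\kappa$ satisfies
\[
\frac{N(\tilde v)}{\tilde v!}\ \ge\
M(\tilde v)^{-M(\alpha)}\,\frac{N(v')}{v'!}\,\frac{N(v'')}{v''!}.
\]
\end{cor}
\proof
Choose general points $p_1,p_2\in U$, then a connector with these ends, and
then a general $t$. For every division of $t$ there are $N(v')$ choices of
$f_1$ and $N(v'')$ choices of $f_2$. By Lemma \ref{direction}, none of them
is tangent to $H_i$. So
\[
N(\tilde v)\ge\frac{(v'+v''-2e)!}{(v'-e)!\,(v''-e)!}\,N(v')N(v'').
\]
It remains to note that
$\tilde v!\le(v'+v''-2e)!\,M(\tilde v)^{M(\alpha)}$.\qed

\subsection{The growth of the counts}
\subsubsection{Complex curves}
Fix a subgroup $\Lambda'\subset\Lambda$ containing $e$, for instance
$\Lambda$ itself. Put
\[
S=\{v\in\Lambda'\mid m_0\ge2,\ N(v)>0\}.
\]
Let $A$ be the smallest coset of a subgroup of $\Lambda$ which contains
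$S$. Let $\cC\subset\Lambda\otimes\bR$ be the asymptotic cone of $S$, that
is, the set of limits of $v^j/\tau_j$ with $v^j\in S$ and
$\tau_j\to\infty$.

\begin{thm}\label{main}
Assume $S\neq\emptyset$. Then $\cC$ is a convex cone, and there is a
concave, positively homogeneous function $s:\cC^\circ\to\bR$ on its
relative interior with the following property. If $v^j\in A$,
$\tau_j\to\infty$ and $v^j/\tau_j\to u\in\cC^\circ$, then $N(v^j)>0$ for
large $j$, and
\[
\lim_{j\to\infty}\frac1{\tau_j}\log\frac{N(v^j)}{v^j!}=s(u).
\]
\end{thm}
\proof
Apply Proposition \ref{connector} to one element of $S$. This gives
$\kappa\in\Lambda'$. By Corollary \ref{super}, $\Sigma=S+\kappa$ is a
semigroup. The group it generates is $A+\kappa$, and the closure of the
cone it spans is $\cC$. Put $b(v+\kappa)=\log(N(v)/v!)$. By
Lemma \ref{upper} and Corollary \ref{super}, $b$ satisfies the assumptions
of Lemma \ref{fekete}.\qed

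\begin{cor}\label{ray}
Suppose $N(v)>0$ and $m_0\ge2$. As $k\to\infty$ through the admissible
integers, $(N(v_k)/v_k!)^{1/k}$ converges to a finite positive limit. In
particular, for some constant $s_0$,
\[
\log N(v_k)=\mu k\log k+s_0k+o(k),\qquad \mu=M(v)-\frac{n-3}{n-1}.
\]
\end{cor}
\proof
Take $\Lambda'=\bZ v+\bZ e$. By Proposition \ref{multiple}, $S$ contains
all $v_k$ with $k\geq n$, and $\cC$ is a ray. Apply Theorem \ref{main} and
Stirling's formula.\qed

\medskip
For $r=0$ this is the statement in the introduction, and
$\mu=-K_X\cdot\beta/(n-1)$.

\subsubsection{Real curves}
The proof of Corollary \ref{super} fails over $\bR$, since one list $t$
need not give many real solutions for all of its divisions. We use
coinciding conditions instead, and permute them. For multiple points of
curves on surfaces, this device appears in \cite{IKS1,IKS2}.

\begin{thm}\label{real}
In the real case, suppose $N_\bR(v)>0$ and $m_0\ge2$. Then, for large
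admissible $k$,
\[
\log N_\bR(v_k)=\mu k\log k+O(k)=\log N(v_k)+O(k).
\]
\end{thm}
\proof
The upper bound follows from Corollary \ref{ray}. For a list $t$ of $M$
conditions, let $n_1,n_2,\dots$ be the multiplicities of its distinct
entries, and put
\[
E(t)=M\log M-\sum n_i\log n_i .
\]
A regular solution is birational onto its image. So the permutations of
equal entries act freely on the regular solutions for $t$. One real regular
solution therefore gives at least
\[
\prod n_i!\ \ge\ \exp\bigl(M\log M-M-E(t)\bigr)
\]
of them. Since $M(v_k)=\mu k+O(1)$, it suffices to find one real regular
solution of type $v_k$ with $E(t)=O(k)$.

Take $U$ and $\kappa$ from Proposition \ref{connector}. Let $E_k$ be the
minimum of $E(t)$ over the real regular solutions of type $v_k$ which have
at least two point conditions in $U$. Such solutions exist for all
admissible $k\ge n$: apply Proposition \ref{multiple}, and move two point
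conditions along the curve to points near $x$.

Let $h\beta$ be the curve class of $\kappa$. Take two such solutions, of
types $v_k$ and $v_l$. Use one point in $U$ of each as an end of a real
connector. By Lemma \ref{direction}, a small move of the second point in
$U$ of each solution produces a gluing datum. Proposition \ref{glue} gives
a real regular solution of type $v_{k+l+h}$, again with two point
conditions in $U$. Its list differs from the union of the two given lists
in a bounded number of entries.

Doubling a list doubles $E$. Adding or removing one entry changes $E$ by
$O(\log M)$. Every large admissible $k$ can be written as $2k'+l+2h$, where
$k',l\ge n$ are admissible and $l$ is bounded. Glue two copies of the same
solution of type $v_{k'}$, and then one of type $v_l$. We obtain
\[
E_k\le2E_{k'}+C\log k,\qquad k'\le k/2 .
\]
By induction $E_k\le C'k-C''\sqrt k$ for suitable constants
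$C'\ge C''>0$.\qed

\begin{rem}\label{limits}
The assumption $m_0\ge2$ cannot be weakened to $m_0\geq 1$, as the fibres
of a $\bP^1$-bundle show. We do not treat sequences in which the proportion
of point conditions tends to zero, and we do not determine the
subexponential terms. Theorem \ref{real} concerns the best real
configuration. It does not prove the conjecture on Welschinger invariants
in \cite{IKS2}.
\end{rem}

\section{Examples}
\subsection{Rationally connected manifolds}
Let $X\subset\bP^\ell$ be rationally connected. Take $r=1$, and let $\cZ_1$
be the family of linear sections of codimension two. Let $\beta$ be the
class of any very free rational curve. For $0<\theta<1$, let $N_k(\theta)$
be the number of rational curves of class $k\beta$ which pass through
$m_0=\lfloor\theta k\rfloor$ general points and meet
\[
m_1=-kK_X\cdot\beta+n-3-(n-1)m_0
\]
general linear sections.

\begin{prop}
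The limit of $k^{-1}\log\bigl(N_k(\theta)/(m_0!\,m_1!)\bigr)$ exists. It is
a finite concave function of $\theta\in(0,1)$.
\end{prop}
\proof
Let $k\ge2$. A general deformation $f$ of a $k$-fold cover of the given
curve is an immersion \cite[II.3.14]{K}. The summands of $f^*T_X$, and
hence those of $\cN_f$, have degree at least $k$. After imposing $m_0$
points, where $2\le m_0\le k+1$, all degrees are at least $-1$.

A linear section through a point of the curve can have any tangent space of
codimension two. So it can be chosen to lower the degree of any one summand
by one. Repeating this gives a regular solution. Thus, for
$\Lambda'=\bZ\beta\times\bZ^2$, the set $S$ contains all types with
$k\geq2$, $2\le m_0\le k+1$ and $\delta=3-n$. Hence $A$ is the whole coset
$\{\delta=3-n\}$ in $\Lambda'$, and the directions with $0<\theta<1$ lie in
$\cC^\circ$. Apply Theorem \ref{main}.\qed

\medskip
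If $X$ is real and has a real point, it contains a real very free curve
\cite{K2}. The same construction then gives a real regular solution, so
Theorem \ref{real} applies to $X$.

\subsection{Gromov--Witten invariants}
Let $X=G/P$, and let $\cZ_1,\dots,\cZ_r$ be the families of translates of
Schubert varieties of codimension at least two. Then $N(v)$ is the
corresponding genus zero Gromov--Witten invariant \cite[Lemma 14]{FP}. So
we have the following answer to the question of \cite{Z} for these spaces.

\begin{prop}
Theorem \ref{main} holds for the genus zero Gromov--Witten invariants of
$G/P$ with Schubert insertions. Corollary \ref{ray} holds for the multiples
of every nonzero such invariant with at least two point insertions.\qed
\end{prop}

With point conditions only, one can start from a line through two points of
$\bP^n$, from a conic through three points of a quadric, or from the curve
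of degree $a$ through three points of the Grassmannian $G(a,2a)$. These
curves are real for the split real forms, so Theorem \ref{real} also
applies.

On a general blow-up of $\bP^2$, the numbers $N(v)$ with $m_0\ge1$ are
again Gromov--Witten invariants \cite[Theorem 4.1]{GP}. For
$-K_X\cdot\beta\ge3$, Corollary \ref{ray} replaces the error term $O(k)$ of
\cite[Theorem 1]{IKS2} by $s_0k+o(k)$.

\end{document}
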